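# Rosenzweig–Porter statistics at the mobility edge of Erdős–Rényi graphs in the critical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the adjacency matrix of Erdős–Rényi graphs with average degree $b\log N$, near the energy $\lambda_{\rm loc}$ at which the density of states is $N^{1/2+o(1)}$. Tarzia predicted that $\lambda_{\rm loc}$ separates fully localized from partially delocalized eigenvectors, and found numerically a critical exponent $\nu_{\rm loc}\approx1$. We prove a scaling limit for this transition. The local eigenvalues and the inverse participation ratios converge jointly to those of the critical Rosenzweig–Porter model. Its coupling is the product of a density of states and a tunnelling amplitude, and we compute both with their prefactors. It follows that the transition takes place in a window of width $1/\log N$, so that $\nu_{\rm loc}=1$. The window is displaced from $\lambda_{\rm loc}$ by an explicit amount of order $1/\log\log N$. The result holds outside a very small set of energies and a set of sizes of logarithmic density zero.

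## I. Introduction

Since Anderson showed that disorder can trap a quantum particle [1], a central question has been what happens at the mobility edge, the energy separating localized from extended states. Tree-like graphs are a natural place to look for exact answers, because their Green's functions obey a closed recursion [2]. For random potentials on such graphs, resonant delocalization and the existence of mobility edges have been proved [3,4].

In Erdős–Rényi (ER) graphs with average degree of order $\log N$, the disorder comes from the degrees. Alt, Ducatez and Knowles showed that the tails of the spectrum are produced by vertices of large degree, on which the eigenvectors concentrate [5,6]. They then proved localization around a single vertex, first at the spectral edge [7] and later for the $N^\mu$ extreme eigenvalues with $\mu<1/24$ [8]. Semilocalization has since been extended to inhomogeneous graphs [9].

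Tarzia [10] argued that the tails contain a second transition. Using Mott's criterion, he placed a mobility edge where the density of states equals $N^{1/2}$, far beyond the range of [8]. His numerical data collapse with an exponent $\nu_{\rm loc}\approx1$, but he noted that they do not exclude other scenarios.

His argument rests on an analogy with the Rosenzweig–Porter (RP) model [11,12], a random diagonal matrix perturbed by weak Gaussian couplings. The critical point of that model describes the classical crossover from Poisson to GOE statistics [13], and its phases have been studied rigorously [14,15].

We address two questions. (i) Where is the mobility edge of the graph, and how wide is the transition? (ii) What are the spectral statistics inside the transition? We answer both by proving that the analogy with the RP model becomes exact in the critical window.

Sections II and III introduce the model and recall earlier results. Section IV states our theorems. Section V studies the cavity Green's functions, and Sec. VI the tunnelling amplitudes. In Sec. VII we derive a cavity equation for the limiting resolvent, which we solve in Sec. VIII. Section IX concludes, and two lemmas are proved in the appendices.

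## II. The model

Let $H$ be a symmetric $N\times N$ matrix with zero diagonal. Its entries above the diagonal are independent, equal to $d^{-1/2}$ with probability $d/N$ and to $0$ otherwise. We take $d=b\log N$. The degrees $k_x$ are asymptotically Poisson, with law $P(k)=e^{-d}d^k/k!$. The eigenvalues and normalized eigenvectors are denoted by $\lambda_j$ and $\psi_j$.

For an energy $\lambda>2$ put

$$
m=\frac{\lambda-\sqrt{\lambda^2-4}}2,\qquad \alpha=\frac\lambda m=1+m^{-2},\qquad Z=\frac{1-m^2}2,\qquad \tau=1-b(\alpha\log\alpha-\alpha+1).
$$

We assume $b<1/(4\log2-2)$. Then the equation $\tau(\lambda_{\rm loc})=1/2$ has a solution $\lambda_{\rm loc}>2$.

## III. The semilocalized phase

A vertex of degree $k>2d$ produces eigenvalues near $\pm\Lambda(k/d)$, where $\Lambda(x)=x/\sqrt{x-1}$. The energy $\lambda$ therefore corresponds to the degree $\alpha d$, and the density of states is $N^{\tau+o(1)}$. We use the following form of this picture.

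**Block approximation** ([6, Sec. 3]). For every $K$, the following holds with probability $1-O(N^{-K})$. There are orthonormal vectors $v_\pm(x)$, indexed by the vertices with degree above a threshold $(2+o(1))d$, such that:

- The vectors $v_\pm(x)$ are supported within distance $O(\sqrt{\log N})$ of $x$. The supports for different $x$ are disjoint.
- If $k_x/d\to\alpha$, then $v_+(x)$ has entry $\sqrt Z+o(1)$ at $x$, and its other entries are $o(1)$.
- One has $\|H-\mathbb EH-\hat H\|\le d^{-1/5}$, where $\hat H=\sum_{x,\pm}\pm\Lambda(k_x/d)\,v_\pm(x)v_\pm(x)^T+K_0$. Here $K_0$ acts on the orthogonal complement of the $v_\pm(x)$, and $\|K_0\|\le2+o(1)$.

The error $d^{-1/5}$ is far larger than the level spacing, so this result does not decide whether different vertices hybridize.

## IV. The mobility edge

### A. A refined rule of thumb

This subsection is heuristic and only motivates the definitions. Two vertices of degree $\alpha d$ are joined on average by $\alpha^2d^L/N$ paths of length $L$, each with amplitude $d^{-L/2}m^{L-1}$. Typically there is no path shorter than

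$$\ell_\star=\lceil\log N/\log d\rceil .$$

Adding the variances of the longer paths, and normalizing the two states, gives the tunnelling amplitude

$$
\sigma=\frac{Z\alpha\, m^{\ell_\star-1}}{\sqrt{N(1-m^2)}}. \tag{1}
$$

The amplitude should be Gaussian when there are many shortest paths. We ensure this by assuming

$$
d^{\ell_\star}/N\to\infty,\qquad d^{\ell_\star-1}/N\to0 . \tag{2}
$$

This holds along a set of $N$ of logarithmic density one.

The energy of a vertex also fluctuates with the degrees of its neighbours. Let $\mathsf n_s$ be the centred Gaussian density of variance $s$. The resulting density of states is

$$
\varrho=\frac{Nd}{Z}\sum_kP(k)\,\mathsf n_{\alpha m^6}(d\lambda-k\bar g),\qquad \bar g=m+\frac{m^5}{(1-m^2)d}. \tag{3}
$$

### B. The scaling limit

Let $(a_v)$ be a Poisson process of unit intensity on $\mathbb R$. Let $W_{uv}=W_{vu}$, for $u\ne v$, be independent centred Gaussians of variance $t^2$. Let $h_K$ be the matrix with diagonal entries $a_v$ and off-diagonal entries $W_{uv}$, restricted to $|a_v|\le K$. This is an RP matrix at its critical point.

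Mark each eigenvalue of $h_K$ with the inverse participation ratio $\|\psi\|_4^4$ of its eigenvector. We denote by $\mathrm{RP}_t$ the limit in law of this marked point process as $K\to\infty$. Its existence is part of the proof.

**Theorem 1.** There are deterministic sets $\mathcal R_N$ of *regular energies*, whose complement in a fixed neighbourhood of $\lambda_{\rm loc}$ has Lebesgue measure at most $\exp(-d^{9/10})$, with the following property. Let $N\to\infty$ along a sequence satisfying (2). Let $\lambda\in\mathcal R_N$ satisfy $\lambda\to\lambda_{\rm loc}$ and $\varrho\sigma\to t\in[0,\infty)$. Then

$$
\Big\{\big(\varrho(\lambda-\lambda_j),\;Z^{-2}\|\psi_j\|_4^4\big)\Big\}_j\ \longrightarrow\ \mathrm{RP}_t\qquad\text{in law.}
$$

The process $\mathrm{RP}_0$ is Poisson with all marks equal to $1$, which is localization around a single vertex. The next result shows that $t$ drives the transition. Let $I(t)$ be the expected sum of the marks of the points of $\mathrm{RP}_t$ in $[0,1]$.

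**Theorem 2.** The process $\mathrm{RP}_t$ is simple and has unit intensity. For $t>0$,

$$1-4t\le I(t)<1,\qquad I(t)\le C/t .$$

### C. Location and width of the transition

**Corollary.** Let $\lambda_c(N)$ be the solution near $\lambda_{\rm loc}$ of $N^{\tau-1/2}\sqrt d\,m^{\ell_\star}=1$. With $m$ and $\tau'$ evaluated at $\lambda_{\rm loc}$,

$$
\lambda_c=\lambda_{\rm loc}-(1+o(1))\frac{\log(1/m)}{|\tau'|\log\log N}.
$$

At $\lambda=\lambda_c+x/\log N$, with $x$ fixed, the coupling is $\varrho\sigma\asymp e^{-|\tau'|x}$. The implied constants do not depend on $x$.

*Proof.* Stirling's formula and (3) give $\varrho\asymp N^\tau\sqrt d$. Hence $\varrho\sigma\asymp N^{\tau-1/2}\sqrt d\,m^{\ell_\star}$. The logarithmic derivative of the last expression is $\tau'\log N+O(\ell_\star)$, and $\ell_\star\sim\log N/\log\log N$. ∎

The mean participation ratio of the limit thus goes from $1$ to $0$ across a window of width $1/\log N$, which is the statement $\nu_{\rm loc}=1$. Two features differ from [10]:

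- The finite-size shift involves $\log(1/m)$ in place of $\log\lambda$.
- Regular energies within $o(1/\log\log N)$ of $\lambda_{\rm loc}$ have $t=0$. Their statistics are asymptotically Poisson, whereas the numerics of [10] suggested Wigner–Dyson statistics there.

## V. Statistics of the cavity Green's functions

### A. Conventions

Until the end of Sec. VII we assume the hypotheses of Theorem 1, so that $\varrho=N^{1/2+o(1)}$. Put $\eta=1/\varrho$, $z=\lambda-i\eta$ and $R=(z-H)^{-1}$.

A quantity is *negligible* if it is $O(N^{-c})$ for some $c>0$. An event is *overwhelming* if it fails with probability $O(N^{-K})$ for every $K$. We discard such failures without comment.

We fix constants $1\gg\zeta_0\gg\gamma\gg\delta\gg\epsilon>0$, each small in terms of the preceding ones. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The trace norm is $\|\cdot\|_{\rm tr}$. Lemmas 1–5 hold uniformly for graphs on $n=N-O(N^{1/4})$ vertices with edge probability $d/N$.

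### B. Reduction to the localization centres

A *hub* is a vertex with $|k_x-\alpha d|\le d^{9/10}$. A vertex is *safe* if $|k_x-\alpha d|>2d^{9/10}$. A given vertex is unsafe with probability $N^{-1/2+o(1)}$.

Let $\mathcal V$ be the set of hubs, and call the graph without them the *core*. Let $R^\circ$ be the resolvent of the core at $\lambda$, extended by zero, and put $g_u=R^\circ_{uu}$. In the spirit of the global approximate eigenvectors of [8], we attach to each hub the state

$$\varphi_v=\delta_v+R^\circ H\delta_v .$$

Let $\Phi$ and $\mathsf V$ be the matrices with columns $\varphi_v$ and $v_+(v)$, for $v\in\mathcal V$.

**Lemma 1.** With overwhelming probability, $\|R^\circ\|\le d$ and $\|\sqrt Z\,\Phi-\mathsf V\|=o(1)$.

The proof is in Appendix A. Our main object is the matrix

$$\mathcal G=\eta Z^{-1}R_{\mathcal V\mathcal V},\qquad\text{with}\quad Q=\|\mathcal G\|_{\rm tr},\quad s_v=(\operatorname{Im}\mathcal G_{vv})^{1/2}.$$

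The identity $\operatorname{Im}R=\eta RR^*$ gives $\|\mathcal G\delta_v\|\le Cs_v$. Schur's formula reads

$$R=R_z^\circ+\Phi_zR_{\mathcal V\mathcal V}\Phi_z^T. \tag{4}$$

The subscript means that $\lambda$ is replaced by $z$, which changes these matrices by $O(\eta d^2)$ in norm. Therefore

$$
\|\eta R-\mathsf V\mathcal G\mathsf V^T\|=o(1),\quad \|R-R^\circ\|_{\rm tr}\le N^{\frac12+o(1)}(1+Q),\quad \|R\|_{\rm HS}^2\le N^{1+o(1)}(1+Q). \tag{5}
$$

We call $\lambda$ *regular* if $\mathbb EQ\le\exp(d^{19/20})$. To bound the irregular set, put $\kappa=d^{-1/10}$ and note that

$$ZQ\le\eta|\mathcal V|/\kappa+\eta\sum_{|\lambda_j-\lambda|\le\kappa}|\lambda_j-z|^{-1}.$$

By the block approximation, the expected number of eigenvalues within $2\kappa$ of $\lambda$ is at most $\varrho\exp(Cd^{9/10})$. So the integral of $\mathbb EQ$ over an interval of length $\kappa$ is at most $\exp(Cd^{9/10})$. Markov's inequality gives the bound in Theorem 1.

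### C. Adding a vertex

Let $x$ have neighbours $u_1,\dots,u_k$, and put $h=d^{-1/2}\sum_i\delta_{u_i}$. Primes refer to the graph without $x$. Then

$$
R=R'+R_{xx}\phi\phi^T,\qquad \phi=\delta_x+R'h,\qquad \frac{Z\varrho}{R_{xx}}=Z\varrho\,(z-h^TR'h)=:A_x-i\Gamma, \tag{6}
$$

where $\Gamma=Z\|\phi\|^2$. For a hub, $\mathcal G_{xx}=1/(A_x-i\Gamma)$.

Given $k$, we treat the $u_i$ as independent uniform vertices. The total variation error $k^2/n$ is negligible even after summing over hubs.

By (6), $\|R-R'\|_{\rm tr}\le1/\eta$, so removing a vertex changes $Q$ by $O(d)$. We write $\Omega$ for the event $Q\le CN^\epsilon$, with an immaterial constant $C$. Finally, $\mathsf u$ denotes an independent variable with a Schwartz density whose Fourier transform is supported in $[-1,1]$.

**Lemma 2.** The following hold on $\Omega$, conditionally on the graph. Let $k\asymp d$, let $u,u_1,\dots,u_k$ be independent uniform vertices, and put $Y=\sum_i(\operatorname{Re}R_{u_iu_i}-\bar g)$.

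(a) Except with probability $N^{-c(\zeta)}$, we have $|g_u-m|\le\zeta$, $|R_{uu}-m|\le\zeta$ and $\|R^\circ\delta_u\|\le C$.

(b) The density of $Y+N^{-1/2+2\epsilon}\mathsf u$ is bounded, has a bounded derivative, and is uniformly within $o(1)$ of $\mathsf n_{km^6/d}$.

(c) For every $K$, $\mathbb P(|Y|>s)\le C_Ke^{-Ks}+N^{-c}$.

The statements about $R^\circ$ do not require $\Omega$, and (b) also holds with $g_u$ in place of $\operatorname{Re}R_{uu}$.

The proof is in Appendix B. We deduce a Wegner-type estimate [16], which says that rare events remain rare at resonance.

**Lemma 3.** Let $B_x\subset\Omega'$ be an event determined by the graph without $x$, by auxiliary randomness, and by at most two thirds of the $u_i$. Suppose that it has probability at most $p$ for each hub degree $k$. Then

$$\mathbb E\sum_{x\in\mathcal V}\frac{1_{B_x}}{1+|A_x|}\le N^{C\epsilon}p^{1/2}.$$

*Proof.* Let $A^0=Z\varrho(\lambda-d^{-1}\sum_i\operatorname{Re}R'_{u_iu_i})$ and $\Delta_{ij}=1+k^2\varrho|R'_{u_iu_j}|$. Then $|A_x-A^0|\le\max_{i\ne j}\Delta_{ij}$, so

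$$\frac1{1+|A_x|}\le C\sum_{i\ne j}\frac{\Delta_{ij}}{\Delta_{ij}+|A^0|}.$$

Condition on the neighbours that determine $B_x$ and $\Delta_{ij}$. Lemma 2(b), applied to the others, bounds the mean of the $(i,j)$ term by $N^{C\epsilon}\eta\Delta_{ij}$. By (5), $\mathbb E[\Delta_{ij}^2;\Omega']\le N^{C\epsilon}$. Apply Cauchy–Schwarz and sum over the $N^{1/2+o(1)}$ hubs. ∎

We also apply this to unions of $N^{o(1)}$ such events. Note that $s_x^2\le C/(1+|A_x|)$.

## VI. Tunnelling amplitudes

### A. The tails of the hub states

Put $\theta_j=(m/\sqrt d)^j$, and define $\beta=o(1)$ by $\theta_j^\beta=m^{2j}$. The mass carried by the small entries of a real vector, and the overlap of two vectors, are measured by

$$M_\theta(\psi)=\sum_u\psi(u)^2\chi(|\psi(u)|/\theta),$$

$$\omega(\psi,\psi')=|\langle\psi,\psi'\rangle|+\sum_{u:\,|\psi(u)|\ge N^{-1/2+\gamma/4}}|\psi(u)\psi'(u)|.$$

For uniform $u$, Lemma 1 gives $\mathbb E_u|\langle f,R^\circ\delta_u\rangle|\le d\|f\|/\sqrt n$. Hence

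$$\mathbb E_u\,\omega(\psi,R^\circ\delta_u)\le N^{-\gamma/4+o(1)}(1+\|\psi\|^2). \tag{7}$$

The function $\Xi(x)=x^2(1-\chi(|x|/\theta))$ vanishes on $[-\theta,\theta]$ and satisfies $|\Xi'(x)|\le C|x|$. Expanding around the largest summand at each vertex gives, for $\theta\ge kN^{-1/2+\gamma/4}$,

$$\Big|M_\theta\Big(\sum_{i\le k}\psi_i\Big)-\sum_{i\le k}M_\theta(\psi_i)\Big|\le Ck\sum_{i\ne j}\omega(\psi_i,\psi_j). \tag{8}$$

**Lemma 4.** Let $\theta\ge N^{-1/2+\gamma/3}$ and $\bar M(\theta)=\mathbb EM_\theta(R^\circ\delta_u)$.

(a) With overwhelming probability, $n^{-1}\sum_uM_\theta(R^\circ\delta_u)-\bar M(\theta)$ is negligible, uniformly in $\theta$.

(b) $\bar M(\theta)\asymp\min(1,\theta)^\beta$. If $3m\theta_j\le\theta\le m\theta_{j-1}/3$, then $\bar M(\theta)=(1+o(1))m^{2j+2}/(1-m^2)$.

(c) Except with negligible probability, $M_\theta(R^\circ\delta_u)\le C\bar M(\theta)$.

*Proof.* (a) Use the regularized resolvent $F$ of Appendix B, which changes by at most $d^C$ in trace norm when an edge is flipped. Along the linear interpolation, the matrix $(\Xi'(F_{uv}))$ has absolute row sums at most $Cd^2/\theta$. So $\sum_{uv}(F_{uv}^2-\Xi(F_{uv}))$ changes by at most $d^C(1+1/\theta)$. The concentration bound of Appendix B applies, and a net gives uniformity.

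(b) Suppose that $u$ and its neighbours are safe. Then $R^\circ\delta_u=g_u(\delta_u+d^{-1/2}\sum_iR^{\circ\prime}\delta_{u_i})$. By (7) and (8), up to an error that is negligible in mean,

$$M_\theta(R^\circ\delta_u)=g_u^2\chi(|g_u|/\theta)+\frac{g_u^2}d\sum_iM_{\theta\sqrt d/|g_u|}(R^{\circ\prime}\delta_{u_i}). \tag{9}$$

By Lemma 2(a), deleting the neighbour $u_i$ changes $g_u$ by a factor $1+O(1/d)$. By size-biasing, the value after deletion again has the law of $g_u$, up to a negligible error. We may therefore average over $u_i$ using (a), and iterate.

Let $\pi_l$ be a product of $l+1$ independent copies of $g_u$, truncated to $[m-\zeta_0,m+\zeta_0]$. After $J=O(\ell_\star)=o(d)$ steps,

$$\bar M(\theta)=\sum_{l<J}\mathbb E\big[\pi_l^2\chi(\pi_ld^{-l/2}/\theta)\big]+O(m^{2J}).$$

This holds up to negligible errors and factors $1+o(1)$ in the weights and arguments. Equation (20) below gives $\mathbb E\pi_l^p=(1+o(1))m^{p(l+1)}$ for fixed $p$. Thus $\pi_l/m^{l+1}\to1$ in every $L^p$.

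In the stated range of $\theta$, a term with $l\ge j$ contributes $(1+o(1))m^{2l+2}$, and the term $l=j-1$ contributes $o(m^{2j})$. Since $\chi(x)\le2/x$, the remaining terms sum to $o(m^{2j})$. Other values of $\theta$ follow by monotonicity.

(c) Let $e(\theta)=\mathbb E(M_\theta(R^\circ\delta_u)-C_0\bar M(\theta))_+$, with $C_0$ large. For $\theta\ge m/4$ this is negligible by Lemma 2(a).

For smaller $\theta$, bound (9) by $d^{-1}\sum_iM_{\theta'}$, where $\theta'=2\theta\sqrt d/m$. Split each summand at the level $C_0\bar M(\theta')$. By (a), (b) and Hoeffding's inequality, the lower parts total at most $C_0\bar M(\theta)$, except with negligible probability. Hence $e(\theta)\le e(\theta')+N^{-c}$. Iterate, and use $\bar M(\theta)=N^{-o(1)}$. ∎

### B. The resonant hubs

Put

$$r=\Big\lfloor\frac{\gamma\log N}{\log d}\Big\rfloor,\quad \bar c=d^{-r/2}m^{r-1},\quad \ell=\ell_\star-r,\quad \theta_\star=\frac\sigma{\bar c},\quad\theta_-=4\theta_\ell,\quad\theta_+=\frac{\theta_{\ell-1}}4 .$$

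The three thresholds are $N^{-1/2+\gamma/2+o(1)}$. Assumption (2) says that $\theta_-\ll\theta_\star\ll\theta_+$. Definition (1) becomes

$$\sigma^2=Z^2\alpha\,d^r\bar c^2\,\frac{\alpha m^{2\ell}}{N(1-m^2)}\asymp\frac{d^r\bar c^2\theta_\star^\beta}N . \tag{10}$$

Partition the core into at most $N^{21\gamma}$ *cells*, according to the value of $g_u$ rounded to a multiple of $N^{-20\gamma}$. Let $\Pi$ be the orthogonal projection onto the functions that are constant on cells and vanish on hubs.

**Lemma 5.** On $\Omega$, outside an event of probability $N^{-\delta/10}$, there is a set $\mathcal A\subset\mathcal V$ with $|\mathcal A|\le N^{2\delta}$ such that:

(a) $\sum_{v\notin\mathcal A}s_v^2\le N^{-\delta/10}$ and $\|\mathcal G\Phi^T\Pi\|\le N^{-1/20}$.

(b) For distinct $v,v'\in\mathcal A$ and $\theta\ge N^{-1/2+\gamma/3}$,

$$M_\theta(\varphi_v)\le C\theta^\beta,\qquad\omega(\varphi_{v'},\varphi_v)\le N^{-\gamma/8},\qquad\|\Pi\varphi_v\|\le N^{-1/4}.$$

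(c) Suppose that $Q\le N^{o(1)}$ in probability, and fix $\zeta>0$. With probability tending to one, every hub with $s_v>\zeta$ satisfies $M_{\theta_\pm}(\varphi_v)=(1+o(1))\alpha m^{2\ell}/(1-m^2)$.

*Proof.* Conditions on the neighbours $u_i$ of a hub $v$ refer to the graph without $v$. Let $\mathcal V_0$ consist of the hubs whose neighbours are all safe and satisfy $\|\Pi R^\circ\delta_{u_i}\|\le N^{-1/3}$. Removing such a hub changes neither the core nor the other hubs.

Since $\|\Pi R^\circ\|_{\rm HS}^2\le d^2N^{21\gamma}$, each of these conditions fails with probability at most $N^{-1/4}$. Lemma 3 gives $\mathbb E[\sum_{v\notin\mathcal V_0}s_v^2;\Omega]\le N^{-1/8+C\epsilon}$. Also $\sum_{v\in\mathcal V_0}\|\Pi\varphi_v\|^2\le N^{-1/6+o(1)}$. This proves the two bounds involving $\Pi$.

Let $\mathcal B$ be the set of hubs with $|\lambda-d^{-1}\sum_{u\sim v}g_u|\le N^\delta\eta$. By Lemma 2(b), $\mathbb E|\mathcal B|\le N^{\delta+o(1)}$. Let $\mathcal A$ be the set of $v\in\mathcal B\cap\mathcal V_0$ for which none of the following occurs:

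1. $\varrho|R_{u_iu_j}-g_{u_i}\delta_{ij}|>N^{\delta/2}$ for some $i,j$.
2. $M_\theta(R^\circ\delta_{u_i})>C\bar M(\theta)$ for some $i$ and some dyadic $\theta$ in the range of Lemma 4.
3. $\omega(\psi,R^\circ\delta_{u_i})>N^{-\gamma/7}$, where $\psi=R^\circ\delta_{u_j}$ with $j\ne i$, or $\psi=\varphi_{v'}$ with $v'\in\mathcal B\setminus\{v\}$.

By (5), Lemma 4(c) and (7), these events have probability at most $N^{-\delta/2+C\epsilon}$.

A hub of $\mathcal V_0\setminus\mathcal B$ for which event 1 does not occur has $|A_v|\ge cN^\delta$ and $\Gamma\le N^{\delta/2+o(1)}$. For such a hub, $s_v^2\le N^{-\delta/2+o(1)}/(1+|A_v|)$. Lemma 3 now gives $\mathbb E[\sum_{v\notin\mathcal A}s_v^2;\Omega]\le N^{-\delta/4+C\epsilon}$, and (a) follows.

For $v\in\mathcal A$ and $\theta<1/2$, (8) gives

$$M_\theta(\varphi_v)=d^{-1}\sum_iM_{\theta\sqrt d}(R^\circ\delta_{u_i})+O(N^{-\gamma/8}).$$

Together with $\|\varphi_v\|\le C$ and event 3, this yields (b).

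For (c), apply Lemma 4 and Hoeffding's inequality to each half of this sum. A relative deviation $\zeta'$ has probability $N^{-c(\zeta')}$. Then use Lemma 3 with $\epsilon$ small compared with $c(\zeta')$. ∎

### C. The couplings are Gaussian

The amplitudes have heavy tails, caused by rare short paths. We control them with

$$X=\sum_{v\in\mathcal V}(s_v-N^{-2\delta})_+^{7/4}.$$

Note that $X\le CN^\delta Q$, and that $X$ is $CN^\delta$-Lipschitz in $\mathcal G$ for the trace norm.

**Proposition 1.** Let $n=N-1$. Let $u_1,\dots,u_k$ be independent uniform vertices with $k/d\to a>0$, and define $h$ and $Y$ as above.

(a) $\mathbb E[\|Rh\|^{1/2};Q\le N^\epsilon/3]\le C(1+\mathbb E[X;Q\le N^\epsilon/2])^{1/2}$.

(b) Suppose that $X$ is tight. Let $\xi$ be an independent standard Gaussian vector indexed by $\mathcal V$. For bounded Lipschitz $F$,

$$\mathbb EF\big(Y,\mathcal G,(Rh)_{\mathcal V}\big)-\mathbb EF\big(Y,\mathcal G,t\sqrt{a/\alpha}\;\mathcal G\xi\big)\to0 .$$

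*Proof.* **Step 1: a forest.** Explore the graph from the $u_i$, which form generation $1$. Let $T$ consist of generations $1,\dots,r-1$, and let $\mathcal E$ be the graph without $T$. The vertices $w$ of generation $r$ are called leaves.

Up to $N^{-1/3}$ in total variation, the following description holds. The forest is a Poisson($d$) Galton–Watson forest. Given its shape, $\mathcal E$ is an ER graph, and the leaves are independent uniform vertices of its core. Except with probability $N^{-\gamma}$, all offspring numbers lie in $(1\pm\zeta_0)d$, and we assume this.

Give each leaf its rounded value of $g_w$ in $\mathcal E$, truncated to $[m-\zeta_0,m+\zeta_0]$. Define $\hat g$ on $T$ by $\hat g_y=(\lambda-d^{-1}\sum_{\text{children}}\hat g)^{-1}$. This recursion preserves an interval $m\pm C\zeta_0$ and contracts by a fixed factor in each generation. Put

$$c_w=d^{-r/2}\prod_{y\text{ ancestor of }w}\hat g_y,\qquad f=\sum_wc_w\delta_w .$$

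Let $c_w^0$ be the weights obtained when all leaves have the value $m$. They depend only on the shape. Contraction and Lemma 2(a) give

$$c_w\le Cc_w^0,\qquad\mathbb E[(c_w/c_w^0-1)^2\mid T,\mathcal E,w]=o(1).$$

Along the ancestral line of a marked leaf, the factors of $c_w^0$ equal $1+O(1/d)$ times independent variables, determined by the side branches. By the expansion leading to (20), these variables have $p$th moment $m^p(1+O(1/d))$. Since $r=o(d)$, we get $\mathbb E\sum_w(c_w^0)^p=(1+o(1))ad^r\bar c^p$ for $p=0,1,2$. Thus

$$\mathbb E\sum_w(c_w^0-\bar c)^2=o(d^r\bar c^2),\qquad\mathbb EU\le C,\quad U:=1+d^{-r}\sum_w\big(1+(c_w^0/\bar c)^2\big). \tag{11}$$

**Step 2: removing the forest.** Suppose that $Q$ or $Q^{\mathcal E}$ is at most $N^\epsilon$. Then both are at most $N^{\gamma+o(1)}$. By (5) and Lemma 2(a), except with probability $N^{-\gamma}$, all leaves are safe and

$$|g_w-m|\le\zeta_0,\qquad|R^{\mathcal E}_{ww'}-g_w\delta_{ww'}|\le N^{-1/3},\qquad\|R^{\mathcal E}\delta_w\|\le N^{2\gamma}.$$

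Schur's formula then gives $R_{TT}=(\mathsf J+O(N^{-19\gamma}))^{-1}$. Here $\mathsf J$ is $\lambda-H_{TT}$ minus the diagonal self-energies of the rounded leaves.

The recursion for $\hat g$ stays positive at a slightly smaller energy, so $\mathsf J\ge c$. The entries of $\mathsf J^{-1}h$ are products of the factors $\hat g/\sqrt d$ along ancestral lines. The two graphs have the same hubs, and therefore

$$\|\mathcal G-\mathcal G^{\mathcal E}\|_{\rm tr}\le N^{-1/3},\qquad\|(Rh-R^{\mathcal E}f)_{\mathcal V}\|\le N^{-\gamma}. \tag{12}$$

By contraction, $Y$ is also within $o(1)$ of a function of the shape.

**Step 3: a moment bound.** From now on all quantities refer to $\mathcal E$. Put

$$\Psi(u)=Z\varrho\sum_v\varphi_v(u)\,\mathcal G\delta_v .$$

By (4), $(Rf)_{\mathcal V}=\sum_wc_w\Psi(w)$, up to the replacement of $\Phi_z$ by $\Phi$. That replacement has a negligible cost, because $\varrho\,\mathcal G(\Phi_z-\Phi)^T\delta_w$ has mean square at most $d^CQ/n$.

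The part $\sum_wc_w\Pi\Psi(w)=Z\varrho\,\mathcal G\Phi^T\Pi f$ is also negligible. Indeed, Lemma 5(a) applies, and $\|\Pi f\|\le\sum_wc_w|\mathrm{cell}(w)|^{-1/2}$ has mean at most $N^{-1/2+12\gamma}$.

Given the cells of the leaves, the weights are fixed and the variables $(1-\Pi)\Psi(w)$ are independent and centred. So for any vector-valued function $\Psi$,

$$\mathbb E\Big[\Big\|\sum_wc_w(1-\Pi)\Psi(w)\Big\|\,\Big|\,T,\mathcal E\Big]\le CU\bar c\,\min\big(d^r\|\Psi\|_{L^1},\,d^{r/2}\|\Psi\|_{L^2}\big), \tag{13}$$

where the norms use the uniform measure on the core. By the $L^2$ bound and Lemma 5(a), the hubs outside $\mathcal A$ contribute negligibly.

For $v\in\mathcal A$, split $\varphi_v$ into its entries below and above $\theta=\theta_\star/s_v$. Lemma 5(b) and a dyadic sum give

$$\|\varphi_v^<\|^2\le C\theta^\beta,\qquad\|\varphi_v^>\|_1\le C\theta^{\beta-1},\qquad|\langle\varphi_v^<,\varphi_{v'}^<\rangle|\le2N^{-\gamma/8}.$$

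Use the $L^2$ bound in (13) for the small entries and the $L^1$ bound for the large ones. By (10) and $\varrho\sigma\le C$, any $\mathcal S\subset\mathcal A$ contributes at most

$$CU\big(\Sigma_{\mathcal S}+\Sigma_{\mathcal S}^{1/2}+o(1)\big),\qquad\Sigma_{\mathcal S}=\sum_{v\in\mathcal S}s_v^{15/8}. \tag{14}$$

Moreover $\sum_{v\in\mathcal A}s_v^{7/4}\le CX+o(1)$.

In the original graph, (4) gives $\|Rh\|\le\|R_z^\circ h\|+C\|(Rh)_{\mathcal V}\|$, and $\mathbb E\|R^\circ_zh\|^2\le C$. Part (a) now follows from (11), (12), (14) and Cauchy–Schwarz. The exceptional events have probability $O(N^{-\delta/10})$. They are harmless because $\mathbb E[\|Rh\|^2;\Omega]\le N^{2\epsilon}$.

**Step 4: the central limit theorem.** By (14) and tightness of $X$, the hubs with $s_v\le\zeta$ contribute a term that vanishes in probability as $\zeta\to0$. The same holds for $\mathcal G\xi$. The number of remaining hubs is tight. Regularity of $\lambda$ and (12) show that Lemma 5(c) applies to them.

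Split each of their states at $2\theta_-$ and at $\theta_+$. The large entries have $\ell^1$ norm $O(\theta_+^{\beta-1})=o(\theta_\star^{\beta-1})$. The middle entries have squared norm $o(m^{2\ell})$. By (13), both parts can be dropped.

The small entries $\varphi_v^<$ satisfy

$$\|\varphi_v^<\|^2=(1+o(1))\frac{\alpha m^{2\ell}}{1-m^2},\qquad\|\Pi\varphi_v^<\|^2=o(m^{2\ell}).$$

For the second bound, pair $\Pi\varphi^<_v$ with $\varphi_v$ minus its middle and large parts, and use $\|\Pi\varphi_v^<\|_\infty\le2\theta_-$.

By (11) we may replace $c_w$ by $\bar c$, with an error $o(1)$ in probability. This leaves the sums

$$Z\varrho\,\bar c\sum_w(1-\Pi)\varphi_v^<(w).$$

Given $T$ and $\mathcal E$, they consist of $(1+o(1))ad^r$ independent, identically distributed, centred terms. Each term is $O(\theta_-/\theta_\star)=o(1)$. By (10) and Lemma 5(b), the covariance matrix tends to $t^2a/\alpha$ times the identity. The central limit theorem and (12) prove (b). ∎

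## VII. The cavity equation in the critical window

### A. Smoothness below the level spacing

For a hub $x$, let $\mathcal D_x=(\sqrt\Gamma,\mathcal G',\phi_{\mathcal V'})$. A *test function* is a bounded Lipschitz function $F(A,\mathcal D)$ that vanishes when $|A|>N^{4\delta}$ or $Q'>4N^\epsilon$. The matrix argument is measured in trace norm.

The next lemma uses local resampling, in the spirit of [8,17]. Resampling one distant vertex moves the energy of a hub by many level spacings, but barely changes its couplings.

**Lemma 6.** For a test function $F$, uniformly in $|s|\le N^{20\delta}$,

$$\mathbb E\sum_{x\in\mathcal V}\big[F(A_x+s,\mathcal D_x)-F(A_x,\mathcal D_x)\big]\quad\text{is negligible.}$$

*Proof.* Put $x_0=x$ and $x_1=u_1$. In the graph without $x$, choose $x_2,\dots,x_r$ successively, each uniformly among the unvisited neighbours of the previous one. Let $\mathcal E$ be the graph without $x_0,\dots,x_r$.

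Condition on the path, on its chords, and on the number of edges from each $x_j$ to $\mathcal E$. Then $\mathcal E$ is an ER graph, and the endpoints $w$ of these edges are independent and uniform. Put $L_j=d^{-1}\sum_{w\sim x_j}\operatorname{Re}R^{\mathcal E}_{ww}$. We call everything *frozen* except $\mathsf u$ and the endpoints attached to $x_r$.

Let $B_1$ be the event that the walk gets stuck, that the path has a chord, that some $x_j$ with $j\ge1$ has degree outside $(1\pm\zeta_0)d$, or that frozen endpoints violate

$$w\text{ safe},\qquad|R^{\mathcal E}_{ww}-m|\le\zeta_0,\qquad\operatorname{Im}R^{\mathcal E}_{ww},\ |R^{\mathcal E}_{ww'}|\le N^{-1/2+\gamma/100}.$$

Let $B_2$ be the event that $|\mathsf u|>N^\epsilon$, or that these conditions fail for an endpoint or pair involving $x_r$, with $\gamma/10$ in place of $\gamma/100$. On $\Omega'$, the two events have probability at most $N^{-\gamma/200}$ and $N^{-\gamma/11}$. Both are unions of $N^{o(1)}$ events involving at most three neighbours of $x$. By Lemma 3 they contribute negligibly.

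Let $A^*$ and $\mathcal D^*$ be the frozen quantities obtained by deleting $x_r$, and let $R^*$ be the resolvent without $x$ and $x_r$. Let $\mathsf J$ be the tridiagonal matrix on $x_1,\dots,x_{r-1}$ with diagonal entries $\lambda-L_j$ and off-diagonal entries $-d^{-1/2}$. Put

$$\mathsf b=d^{-1}(\mathsf J^{-1})_{1,r-1},\qquad\mathsf c=d^{-1}(\mathsf J^{-1})_{r-1,r-1}.$$

Outside $B_1$ we have $\mathsf b=d^{-r/2}e^{O(r)}=N^{-\gamma/2+o(1)}$, and

$$A^*=Z\varrho\big(\lambda-L_0-d^{-1}(\mathsf J^{-1})_{11}\big)+O(N^{\gamma/50}). \tag{15}$$

Let $h_r$ be the neighbour vector of $x_r$. Outside $B_1\cup B_2$, Schur's formula gives

$$h^TR^*h_r=\mathsf b+O(N^{-\frac12+\frac\gamma9}),\qquad R'_{x_rx_r}=\frac1{\lambda-\mathsf c-L_r}+O(N^{-\frac12+\frac\gamma9}),\qquad\|R^*h_r\|\le N^{\gamma/10}.$$

Put $\hat L=L_r+d^{-1}N^{-1/2+2\epsilon}\mathsf u$ and

$$\hat A=A^*-\frac{Z\varrho\,\mathsf b^2}{\lambda-\mathsf c-\hat L}.$$

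Applying (6) to $x_r$ shows that $(A_x,\mathcal D_x)$ is within $O(N^{-\gamma/3})$ of $(\hat A,\mathcal D^*)$. By Lemma 3, these errors have a negligible sum.

We may therefore replace $F(A_x+s,\mathcal D_x)$ by

$$I_s=1_{B_1^c}\,\chi\big(|\hat L-m|/3\zeta_0\big)\,F(\hat A+s,\mathcal D^*),$$

provided that $B_2$ also contributes negligibly to $I_s$. To check this, use (15) and apply Lemma 2(b) to $L_0$. The total contribution is at most $N^{\gamma/50-\gamma/11+C\epsilon}$.

Finally, condition on the frozen data. By Lemma 2(b), the density of $\hat L$ and its derivative are $O(d^2)$. The map $\hat L\mapsto\hat A$ is smooth, with derivative of order $\varrho\,\mathsf b^2=N^{1/2-\gamma+o(1)}$. So the density of $\hat A$, weighted by the cutoff, has derivative at most $N^{-1+2\gamma+o(1)}$.

Hence $|\mathbb E(I_s-I_0)|\le N^{-1+2\gamma+25\delta}$, which is negligible after summing over hubs. ∎

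Let $\mathsf w$ be a smooth even probability density rescaled to have support $[-N^{20\delta},N^{20\delta}]$. Put

$$e_k=d\lambda-k\bar g,\qquad\tilde A=Z\varrho\,d^{-1}\big(e_k-Y-N^{-1/2+2\epsilon}\mathsf u\big),\qquad\bar F(\mathcal D)=\int F(a,\mathcal D)\,da ,$$

where $Y$ is computed with $R'$.

Averaging Lemma 6 against $\mathsf w$ turns $F(A_x,\mathcal D_x)$ into $\int F(a,\mathcal D_x)\mathsf w(a-A_x)\,da$. The event $|A_x-\tilde A|>N^{5\delta}$ is covered by pair events of probability $N^{-10\delta+C\epsilon}$, so Lemmas 2(b) and 3 allow us to discard it. On its complement, replacing $\mathsf w(a-A_x)$ by $\mathsf w(\tilde A)$ costs $N^{-11\delta+o(1)}$ in total. We obtain

$$\mathbb E\sum_{x\in\mathcal V}F(A_x,\mathcal D_x)=\sum_k(1+o(1))NP(k)\,\mathbb E_k\big[\mathsf w(\tilde A)\bar F(\mathcal D)\big]+o(1). \tag{16}$$

Here $k$ runs over the hub degrees, and $\mathbb E_k$ is the expectation for a vertex with $k$ uniform neighbours.

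### B. Tightness

We first bound the terms of (16). Divide the neighbours into thirds, and let $\Theta\ge0$ depend only on the cavity graph and on one third. If $\mathsf w(\tilde A)\ne0$ and $|\mathsf u|\le N^\epsilon$, then some third contributes at least $(|e_k|-1)/3$ to $|Y|$. Condition on these two thirds, and apply Lemma 2(b) to the remaining one. With Lemma 2(c), this gives

$$\mathbb E_k[\mathsf w(\tilde A)\Theta;\Omega']\le\frac{d}\varrho\,\big(\mathbb E[\Theta^2;\Omega']\big)^{1/2}\big(C_Ke^{-K|e_k|}+N^{-c}\big). \tag{17}$$

The factor $NP(k)d/\varrho$ is at most $\min(C^{1+|e_k|},N^{o(1)})$. So the bounds (17) are summable in (16), with uniformly small tails.

Now take

$$F=\chi(Q'/2N^\epsilon)\Big(\sqrt{\Gamma/(A^2+\Gamma^2)}-N^{-2\delta}\Big)_+^{7/4}.$$

Then $\bar F\le C\Gamma^{1/8}$. If $h^1,h^2,h^3$ are the parts of $h$ coming from the three thirds, then $\Gamma^{1/8}\le C\sum_j(1+\|R'h^j\|)^{1/4}$. Writing $\bar X=\mathbb E[X;Q\le N^\epsilon]$, we get

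$$\bar X\le C+C\max\big(\mathbb E[\|R'h^j\|^{1/2};Q'\le4N^\epsilon]\big)^{1/2},$$

where the maximum is over $j$ and the hub degrees.

By (5) and regularity, the part $Q'>N^\epsilon/3$ of this expectation is at most $N^{o(1)}\mathbb E[Q'^{1/4};Q'>N^\epsilon/3]=o(1)$. Proposition 1(a) applies to the rest.

It remains to compare the sizes $N-1$ and $N$. Except with probability $N^{-\gamma}$ on $\Omega$, a uniformly chosen vertex and its neighbours are safe, with $|R_{xx}|\le C$ and $\|\phi\|^2\le N^{1/10}$. By (6), its removal then changes $\mathcal G$ by at most $N^{-1/3}$ in trace norm.

Hence $\bar X\le C+C(1+\bar X)^{1/4}$, so $\bar X\le C$. Since $\mathbb P(Q>N^\epsilon)\to0$, the variable $X$ is tight, for both sizes.

### C. The limiting equation

We regard $\mathcal G$ as a symmetric Hilbert–Schmidt matrix, up to relabelling of the sites and insertion of zero rows. Tightness of $X$ and Lemma 5(a) make $\mathcal G$ tight in this space.

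By (5), every subsequential limit is normal and satisfies $\operatorname{Im}\mathcal G=\mathcal G\mathcal G^*$. The matrices for the sizes $N$ and $N-1$ have the same limit. Its *sites* are the nonzero rows.

Given $a\in\mathbb R$ and an independent standard Gaussian vector $\xi$, add a new site $*$ by setting

$$\mathcal G^+=\mathcal G\oplus0+\frac{\phi\phi^T}{a-i\|\phi\|^2},\qquad\phi=(t\,\mathcal G\xi,\,1).$$

**Proposition 2.** Every subsequential limit satisfies, for measurable $F\ge0$,

$$\mathbb E\sum_vF(\mathcal G,v)=\int da\;\mathbb EF(\mathcal G^+,*). \tag{18}$$

*Proof.* It suffices to treat bounded Lipschitz $F$ that vanish unless $\operatorname{Im}\mathcal G_{vv}$ is bounded below and $\|\mathcal G\|_{\rm HS}$ is bounded above. Both sides are then expectations of bounded continuous functions.

At finite $N$, Lemma 3 lets us discard the hubs with an unsafe neighbour. For the others, (6) gives $\mathcal G=\mathcal G'+\phi_{\mathcal V}\phi_{\mathcal V}^T/(A_x-i\Gamma)$. After inserting the cutoff in $Q'$, we can apply (16).

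By (4), $\phi=\Phi_z\phi_{\mathcal V}$, so Lemma 1 gives $\Gamma=(1+o(1))\|\phi_{\mathcal V}\|^2$. Thus $\bar F$ becomes a bounded Lipschitz function of $(\mathcal G',\phi_{\mathcal V'})$. By (17), we only need to treat bounded $e_k$.

Divide the neighbours into groups of relative sizes $1-\zeta$ and $\zeta$. We first drop the second group from $\phi$. Apply Lemma 2(b) to the first group and Proposition 1(b) to the second. The error is $O(\sqrt\zeta)+o(1)$, in units of $d/\varrho$.

Next we integrate $\mathsf w(\tilde A)$ over the second group. Lemma 2(b) gives

$$\frac d{Z\varrho}\big(\mathsf n_{\zeta\alpha m^6}(e_k-Y_1)+o(1)\big),$$

where $Y_1$ is the contribution of the first group. Given the cavity graph, $Y_1$ is asymptotically Gaussian with variance $(1-\zeta)\alpha m^6$. By Proposition 1(b), we may replace $\phi_{\mathcal V'}$ by $t\sqrt{1-\zeta}\,\mathcal G'\xi$, with $\xi$ independent of $Y_1$.

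Letting $\zeta\to0$, we obtain the right side of (18) multiplied by

$$\sum_kNP(k)\frac d{Z\varrho}\,\mathsf n_{\alpha m^6}(e_k).$$

This factor tends to $1$ by (3). ∎

## VIII. Relationship with the Rosenzweig–Porter model

Equation (18) is an operator version of Mecke's characterization of the Poisson process [18]. Bordering by a Gaussian row also underlies the bead process of [19]. We now show that (18) has a unique solution. In this section $z$ is an arbitrary point of the upper half-plane, and constants may depend on $t$.

**Proposition 3.** Let $\mathcal G$ be a random symmetric Hilbert–Schmidt matrix satisfying $\operatorname{Im}\mathcal G=\mathcal G\mathcal G^*$ and (18). Then $\mathcal G$ determines an array $(a_v,W_{uv})$ with the law of Sec. IV B, and $\|(h_K-i)^{-1}-\mathcal G\|_{\rm HS}\to0$ in probability.

*Proof.* Write $\mathcal G=\sum_j\psi_j\psi_j^T/(\mu_j-i)$, with real $\mu_j$ and real orthonormal $\psi_j$. Define $\mathcal G(z)$ by replacing $i$ with $z$.

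The variables $\xi_j=\langle\xi,\psi_j\rangle$ are independent standard Gaussians. Schur's formula for finite-rank truncations gives, in the limit,

$$\mathcal G^+(z)=\mathcal G(z)\oplus0+\frac{\phi_z\phi_z^T}{D(z)},\qquad\phi_z=(t\,\mathcal G(z)\xi,1),$$

$$D(z)=a-z-t^2\sum_j\xi_j^2\Big(\frac1{\mu_j-z}-\operatorname{Re}\frac1{\mu_j-i}\Big).$$

The added term has trace norm $\|\phi_z\|^2/|D(z)|\le1/\operatorname{Im}z$.

**Step 1: a law of large numbers.** Let $S(z)=\operatorname{Tr}\mathcal G(z)$. Its imaginary part and its differences are well defined. Since $\int\operatorname{Im}D(z)^{-1}da=\pi$, equation (18) gives $\mathbb E\operatorname{Im}S(z)=\pi$. So the $\mu_j$ have unit intensity.

Let $y=\operatorname{Im}z\ge1$. Take $\Delta=\operatorname{Im}S(z)-\pi$ or $\Delta=S(2iy)-S(iy)$, and let $\Theta=\bar\Delta/\max(1,|\Delta|)$. Compute $\mathbb E[\Delta\Theta]$ with (18).

Adding a site changes $\Theta$ by $O(1/y)$. If this change is ignored, the result is zero, because $\int(D(2iy)^{-1}-D(iy)^{-1})\,da=0$. Moreover

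$$\mathbb E\int\big|D(2iy)^{-1}-D(iy)^{-1}\big|\,da\le\frac\pi y\,\mathbb E|D(2iy)-D(iy)|\le C .$$

Hence

$$\mathbb E\min(|\Delta|,|\Delta|^2)\le C/y. \tag{19}$$

For the first choice of $\Delta$, the constant does not depend on $t$.

From now on, $y$ runs over powers of two. By (19), the limit $S_*(z)=i\pi+\lim_y[S(z)-S(iy)]$ exists almost surely, and $\operatorname{Im}S_*=\operatorname{Im}S$. Therefore

$$D(z)=a_*-z-\Sigma(z),\qquad\Sigma(z)=t^2\Big(S_*(z)+\sum_j\frac{\xi_j^2-1}{\mu_j-z}\Big).$$

The difference $a_*-a$ is real and depends only on $(\mathcal G,\xi)$. We may thus integrate over $a_*$ in (18). Also $\mathbb E|\Sigma(iy)-i\pi t^2|\le Cy^{-1/2}$.

**Step 2: recovering the array.** Define

$$a_v=\lim_y\big(\mathcal G_{vv}(iy)^{-1}+iy\big)+i\pi t^2,\qquad W_{uv}=\lim_yy^2\,\mathcal G_{uv}(iy).$$

For the new site, the first limit exists and equals $a_*$. By (18), it then exists for all sites. This implies $-iy\,\mathcal G_{vv}(iy)=1+O(1/y)$.

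It follows that $-iy(\mathcal G(iy)\xi)_v-\xi_v$ has variance $O(1/y)$, so it tends to zero almost surely. Hence $W_{*v}=-t\xi_v$, and by (18) all the $W_{uv}$ exist.

Adding a site changes the old entries of $\mathcal G(iy)$ by $O(y^{-3})$, so it leaves the old $a_v$ and $W_{uv}$ unchanged. For the array, (18) is therefore Mecke's equation for adding a Lebesgue-distributed point with independent Gaussian couplings. Induction on the number of points in $[-K,K]$ identifies its law.

**Step 3: recovering the resolvent.** Let $\mathcal S=\{v:|a_v|\le K\}$, and let $P$ be the projection onto its complement. By (18) and $\mathbb E|\Sigma(i)|\le C$,

$$\mathbb E\|\mathcal GP\|_{\rm HS}^2=\int_{|a|>K}\mathbb E\operatorname{Im}\frac{1}{a-i-\Sigma(i)}\,da\le\frac CK .$$

Next put $c_K=S_*(i)-\sum_{v\in\mathcal S}\mathcal G_{vv}$. For $y\asymp K$,

$$c_K=S_*(iy)+\sum_v\big[1_{v\notin\mathcal S}\,\mathcal G_{vv}(i)-\mathcal G_{vv}(iy)\big].$$

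By (18) and Cauchy–Schwarz in $a$, replacing each $\mathcal G_{vv}(z)$ by $1/(a_v-z)$ costs $O(K^{-1/2})$ in mean. The resulting Poisson sum has mean $-i\pi+O(1/K)$ and variance $O(1/K)$. Thus $\mathbb E|c_K|\le CK^{-1/2}$.

Consider the residual $\mathsf r=(h_K-i)\mathcal G_{\mathcal S\mathcal S}-1$. In the enlarged system, its row at the new site is the restriction to $\mathcal S\cup\{*\}$ of

$$(t\,\mathcal GP\xi,\,0)+\frac{\phi}{D(i)}\Big(\Sigma(i)-t^2\xi^T(1-P)\mathcal G\xi\Big).$$

The last bracket equals $t^2c_K$ plus the centred Gaussian quadratic form of $t^2P\mathcal G$. Since $\|\phi\|\le|D(i)|$, the row has mean norm $O(K^{-1/2})$. Writing $\mathsf r_v$ for the rows, (18) gives

$$\mathbb E\sum_{v\in\mathcal S}\frac{\|\mathsf r_v\|}{1+|a_v|}\le CK^{-1/2}\log K .$$

Finally, let $\mathcal G_K=(h_K-i)^{-1}$. Wegner's estimate [16] bounds the eigenvalue intensity of $h_K$ by $1$, so $\mathbb E\|\mathcal G_K\|_{\rm tr}\le C\log K$. Removing a site changes this trace norm by at most $1$.

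The self-energies of $h_K$ are Gaussian quadratic forms in these cavity resolvents. With probability tending to one, they are therefore all at most $\log^3K$ in modulus. Schur's formula then gives $(1+|a_v|)\|\mathcal G_K\delta_v\|\le C\log^3K$ for all $v\in\mathcal S$. Hence

$$\|\mathcal G_{\mathcal S\mathcal S}-\mathcal G_K\|_{\rm HS}=\|\mathcal G_K\mathsf r\|_{\rm HS}\le\sum_v\|\mathcal G_K\delta_v\|\,\|\mathsf r_v\|\to0$$

in probability. Since $\|\mathcal GP\|_{\rm HS}\to0$ as well, the proposition follows. ∎

**Proof of Theorems 1 and 2.** Every $t\ge0$ is attained along a suitable sequence of regular energies. So (18) has a solution for every $t$, and by Proposition 3 its law is unique. In particular, the finite-$N$ matrices $\mathcal G$ converge in law.

The eigenvalues of the enlarged system that have weight on $*$ are the zeros of $D$. For almost every $a$ they differ from the old eigenvalues, so they are simple. By (18), all the $\mu_j$ are simple.

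Norm convergence of normal operators implies convergence of isolated eigenvalues and of their eigenprojections. Applied to $\mathcal G_K$, this shows that $\mathrm{RP}_t$ exists and equals $\{(\mu_j,\|\psi_j\|_4^4)\}$.

Now apply the same fact to $\eta R=(\varrho(\lambda-H)-i)^{-1}$, using (5). The rescaled eigenvalues of $H$ converge to the $\mu_j$. The eigenvectors are $\sum_v\psi_j(v)v_+(v)+o(1)$, where $\psi_j$ is the limiting eigenvector. Their fourth powers sum to $Z^2\|\psi_j\|_4^4+o(1)$, because the $v_+(v)$ have disjoint supports and only one large entry each. This proves Theorem 1.

At a zero $\mu$ of $D$, the weight on $*$ is $-1/D'(\mu)$. Changing variables from $a$ to $\mu$ in (18) gives

$$I(t)=\int_0^1d\mu\;\mathbb E\Big(1+t^2\sum_j\frac{\xi_j^2}{(\mu_j-\mu)^2}\Big)^{-1}.$$

This is less than $1$ for $t>0$. Unit intensity gives

$$1-I(t)\le\int\mathbb E\min(1,t^2\xi_1^2/x^2)\,dx\le4t .$$

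For $t\ge1$, the sum over $j$ is at least $\sum_j\xi_j^2/((\mu_j-\mu)^2+t^2)$. By (19) at $z=\mu+it$ and Chebyshev's inequality, this exceeds $1/t$ except with probability $C/t$. Hence $I(t)\le C/t$. ∎

## IX. Conclusions and perspectives

We have shown that the localization transition predicted in [10] has a scaling limit, given by the critical RP model with coupling $t=\varrho\sigma$. This locates the mobility edge to within $O(1/\log N)$ and gives $\nu_{\rm loc}=1$. Inside the window, the mass of an eigenvector lies around a tight random number of hubs. Because the degrees are integers, the sum (3) also depends on the fractional part of $\alpha d$, so a data collapse should use the variable $\varrho\sigma$.

The theorem leaves three questions open:

- It takes $N\to\infty$ at fixed $t$. It does not treat the interior of the partially delocalized phase, and we have not proved that $\mathrm{RP}_t$ tends to the GOE process as $t\to\infty$.
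- When (2) fails, the number of shortest paths is of order one. We expect an RP limit whose couplings have a compound Poisson component.
- We expect the restriction to regular energies to be unnecessary.

## Appendix A: Proof of Lemma 1

Let $\kappa=d^{-1/10}$. Suppose that $(\lambda-H)f=p+q$, with $p$ supported on $\mathcal V$. We claim that

$$\|f-Z^{-1/2}\mathsf Vf_{\mathcal V}\|\le C\kappa^{-1}\|q\|+o(\|f\|).$$

Taking $f_{\mathcal V}=0$ gives $\|R^\circ\|\le C/\kappa$. Taking $f$ in the range of $\Phi$, for which $q=0$, gives the second assertion of the lemma.

Normalize so that $\|f\|+\kappa^{-1}\|q\|=1$. Let $\mathbf e$ be the normalized constant vector, and put $\theta=\sqrt d\,\langle\mathbf e,f\rangle$. The block approximation gives

$$(\lambda-\hat H)f=p+q+\theta\mathbf e+O(d^{-1/5}).$$

The supports of the $v_\pm(x)$ cover at most $N^{1-c}$ vertices, so the restriction of $\mathbf e$ to them is negligible. Restricting the equation to $\mathcal V$ gives $\|p\|\le C$, and then $|\theta|\le C$. We now project it onto four subspaces.

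1. On the vectors $v_+(x)$ with $x\in\mathcal V$, we have $|\lambda-\Lambda(k_x/d)|\le C\kappa$. This gives $\|p\|\le C\kappa$.
2. On the complement of all the $v_\pm(x)$, the component of $f$ is $\theta(\lambda-K_0)^{-1}\mathbf e+O(\kappa)$. Pair this with $\mathbf e$ and use $\lambda-K_0\ge c$. We get $\theta=O(\kappa)$, so the whole component is $O(\kappa)$.
3. The component on the vectors $v_-(x)$ is $O(\kappa)$.
4. The vectors $v_+(x)$ with $x\notin\mathcal V$ are orthogonal to $p$, and $|\lambda-\Lambda(k_x/d)|\ge c\kappa$. The corresponding component is at most $C\kappa^{-1}(\|q\|+d^{-1/5})$.

So $f$ lies in the range of $\mathsf V$ up to the claimed error. Evaluating on $\mathcal V$ identifies the coefficients. ∎

## Appendix B: Proof of Lemma 2

**A priori bound.** Fix $2<\lambda_0<\lambda_{\rm loc}$. By the block approximation and interlacing, the core has at most $N^{1-c}$ eigenvalues outside $[-\lambda_0,\lambda_0]$. Except with negligible probability, the spectral measure at a uniform vertex $u$ therefore has negligible mass there.

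Except with negligible probability, a ball of fixed radius around $u$ is also a tree with degrees in $(1\pm\zeta')d$. Any fixed number of moments of the spectral measure are then close to those of the semicircle law. With $\|R^\circ\|\le d$, this gives $|g_u-m|\le\zeta$ and $\|R^\circ\delta_u\|\le C$.

**Concentration.** Extend the core matrix by zero. Let $F$ be the result of applying to it a smooth function that equals $1/(\lambda-x)$ for $|\lambda-x|\ge1/d$. With overwhelming probability, $F=R^\circ$ on the core. The rows of hubs are too few to affect the averages considered.

Flipping an edge changes the status of at most two vertices, so it changes the core matrix by $O(1)$ in trace norm. By Fourier inversion, $F$ changes by at most $d^C$ in trace norm.

By the martingale Bernstein inequality [20], a function of the edges with differences at most $D$ lies within $DN^{1/2+o(1)}$ of its mean, with overwhelming probability. So the empirical average of a bounded $q$-Lipschitz function of $g_u$, with $q\ge1$, is deterministic up to $qN^{-1/2+o(1)}$. The same precision covers the removal of a vertex. With (5), this proves (a).

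**Moments.** If $u$ and its neighbours are safe, then

$$g_u=(\lambda-S-\varepsilon)^{-1},\qquad S=d^{-1}\sum_ig'_{u_i},\qquad\mathbb E\varepsilon^2\le N^{-1+o(1)} .$$

Expand $g_u=m+m^2(S-m)+m^3(S-m)^2+O(|S-m|^3)$. Up to negligible errors, $S$ has mean $\mathbb Eg_u$, variance $(m^2+o(1))/d$, and $j$th central moment $O(d^{-j/2})$. Since $\mathbb Eg_u\to m$, we obtain

$$\mathbb Eg_u=\bar g+o(1/d),\qquad\operatorname{Var}g_u=\frac{m^6+o(1)}d,\qquad\mathbb E(g_u-m)^4=O(d^{-2}). \tag{20}$$

To prove (c), discard the vertices with $|g_u-m|>1$ or $|R_{uu}-g_u|>d^{-2}$. On the others, the mean of $e^{\pm K(g_u-\bar g)}$ is at most $1+C_K/d$. Chernoff's bound applies.

**Fourier bounds.** Let $\hat\nu(q)=\mathbb Ee^{iqg_u}$, and let $c_1$ be a small constant. We claim that

$$|\hat\nu(q)|\le\begin{cases}1-cq^2/d,&0\le q\le c_1\sqrt d,\\ 1-c,&c_1\sqrt d\le q\le d^{9/8},\\ o(1),&d^{9/8}\le q\le N^{1/2-\epsilon}.\end{cases} \tag{21}$$

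The first line follows from (20).

Suppose that (21) holds up to a frequency $q_0\ge c_1\sqrt d$. By concentration, it holds for the empirical law up to a negligible error. Let $Y^\circ=\sum_{i\le k}(g_{u_i}-\bar g)$ with $k\asymp d$, and apply Fourier inversion to $Y^\circ+\mathsf u/q_0$.

The first range gives the Gaussian density $\mathsf n_{km^6/d}$, by dominated convergence. The second contributes $d^C(1-c)^k$, which is negligible. The third contributes less than any power of $1/N$. The same bounds control the derivative of the density.

So (b) holds at resolution $1/q_0$. Its error is uniform in $q_0$, as long as $|\hat\nu|$ stays below a sufficiently small constant in the third range.

Now let $q\le\min(q_0d^{3/4},N^{1/2-\epsilon})$, and condition on $k=d+O(d^{2/3})$. In

$$\mathbb E\exp\Big(\frac{iq}{\lambda-(k\bar g+Y^\circ)/d-\varepsilon}\Big)$$

we may drop $\varepsilon$ and add $\mathsf u/q_0$ to $Y^\circ$, at a cost $o(1)$. We may then replace $Y^\circ$ by a Gaussian, in total variation.

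If $q/d$ is bounded, the modulus is $\exp(-m^{10}q^2/2d^2)+o(1)$. If $q/d\to\infty$, integration by parts gives $o(1)$. This establishes (21) for $q\ge c_2d$ in the extended range, for any fixed $c_2>0$.

For $c_1\sqrt d\le q\le c_2d$, add $j=\lfloor\pi d/(m^3q)\rfloor=O(\sqrt d)$ neighbours to $u$. If $c_2$ is small, this changes the phase $qg_u$ by an amount in $[\pi/2,3\pi/2]$, with probability $1-o(1)$. The laws of $k$ and $k+j$ have overlap bounded below. Hence $|\hat\nu(q)|\le1-c$.

Starting from $q_0=c_1\sqrt d$, induction proves (21). Finally, on $\Omega$, (5) gives $n^{-1}\sum_u|R_{uu}-g_u|\le N^{-1/2+\epsilon+o(1)}$. So the same Fourier bounds hold for the empirical law of $\operatorname{Re}R_{uu}$, up to $q=N^{1/2-2\epsilon}$. This proves (b). ∎

## References

1. P. W. Anderson, Phys. Rev. **109**, 1492 (1958).
2. R. Abou-Chacra, P. W. Anderson and D. J. Thouless, J. Phys. C **6**, 1734 (1973).
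3. M. Aizenman and S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, arXiv:1104.0969.
4. S. Liu and P. Lopatto, *Mobility edge for the Anderson model on random regular graphs*, arXiv:2603.14230.
5. J. Alt, R. Ducatez and A. Knowles, *Extremal eigenvalues of critical Erdős–Rényi graphs*, Ann. Probab. **49**, 1347 (2021).
6. J. Alt, R. Ducatez and A. Knowles, *Delocalization transition for critical Erdős–Rényi graphs*, Commun. Math. Phys. **388**, 507 (2021).
7. J. Alt, R. Ducatez and A. Knowles, *Poisson statistics and localization at the spectral edge of sparse Erdős–Rényi graphs*, arXiv:2106.12519.
8. J. Alt, R. Ducatez and A. Knowles, *Localized phase for the Erdős–Rényi graph*, arXiv:2305.16294.
9. T. Buc-d'Alché and A. Knowles, *Semilocalization for inhomogeneous random graphs*, arXiv:2604.11682.
10. M. Tarzia, *Fully localized and partially delocalized states in the tails of Erdős–Rényi graphs in the critical regime*, arXiv:2112.11560.
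11. N. Rosenzweig and C. E. Porter, Phys. Rev. **120**, 1698 (1960).
12. V. E. Kravtsov, I. M. Khaymovich, E. Cuevas and M. Amini, New J. Phys. **17**, 122002 (2015).
13. A. Pandey, Chaos Solitons Fractals **5**, 1275 (1995); H. Kunz and B. Shapiro, Phys. Rev. E **58**, 400 (1998).
14. P. von Soosten and S. Warzel, Lett. Math. Phys. **109**, 905 (2019).
15. G. Cipolloni, L. Erdős and J. Henheik, *On a Rosenzweig–Porter-type model*, arXiv:2607.02446.
16. F. Wegner, Z. Phys. B **44**, 9 (1981).
17. R. Bauerschmidt, J. Huang and H.-T. Yau, Commun. Math. Phys. **369**, 523 (2019).
18. J. Mecke, Z. Wahrscheinlichkeitstheorie verw. Geb. **9**, 36 (1967).
19. J. Najnudel and B. Virág, Probab. Theory Relat. Fields **179**, 589 (2021).
20. C. McDiarmid, *Concentration*, in *Probabilistic Methods for Algorithmic Discrete Mathematics* (Springer, 1998).
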